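\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\def\Isom{\operatorname{Isom}}
\def\id{\operatorname{id}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Thm}{Theorem}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}
\sloppy
\title{On splitting theorems for CAT(0) spaces quasi-isometric to products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a proper CAT(0) space on which a group acts cocompactly,
and either properly or without a fixed point at infinity.
We prove that if $X$ is quasi-isometric to a product $\Gamma_1\times\Gamma_2$
of finitely generated groups, then a closed convex quasi-dense subspace of $X$
splits as $X_1\times X_2$, where $X_i$ is quasi-isometric to $\Gamma_i$.
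We also prove that quasi-isometries between such spaces preserve
the de Rham decomposition.
No discrete group of isometries and no extension of geodesics is required.
An example shows that cocompactness alone is not sufficient.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

Our aim is to show that the product decompositions of a cocompact CAT(0) space
are determined by its quasi-isometry type, the only obstruction being
a fixed point at infinity.

Splitting theorems for isometric actions of product groups go back to
\cite{GW}, \cite{LY} and \cite{S}; for CAT(0) spaces see
\cite{BH}, \cite{Mo} and \cite{CM1}.
Our starting point is the main theorem of T.~Hosaka \cite[Theorem~3]{Ho}.
It states that if $\Gamma_1\times\Gamma_2$ acts geometrically
(i.e.\ properly and cocompactly by isometries) on a CAT(0) space $X$,
then a closed convex quasi-dense subspace of $X$ splits, and
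$\partial X$ is homeomorphic to $\partial X_1*\partial X_2$ for some convex subspaces
$X_i$ on which $\Gamma_i$ acts geometrically.
These results depend on having commuting isometries.
We replace the action of the product by a quasi-isometry.

All CAT(0) spaces below, apart from Tits cones and asymptotic cones, are proper.
We call $X$ {\it cocompact} if $\Isom(X)$ acts cocompactly.
An action is {\it minimal} if there is no non-empty proper closed convex invariant subspace.
We say that a cocompact CAT(0) space $Z$ is {\it prime},
if $Z$ is not a point, a line or a non-trivial product, and
$\Isom(Z)$ acts minimally and fixes no point of $\partial Z$.
We say that a CAT(0) space is {\it admissible},
if it has a closed convex quasi-dense subspace
$$\R^n\times Y_1\times\dots\times Y_m\qquad(n,m\ge 0)$$
with each $Y_k$ prime.
By work of P.-E.~Caprace and N.~Monod, $X$ is admissible whenever
some group acts on it cocompactly, and either properly or without a fixed point
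in $\partial X$ (Lemma~\ref{core}).

After preparations in Sections~2--4, we prove the following two theorems in Section~5.
Here $\pi_k$ denotes the projection to the $k$-th prime factor.

\begin{Thm}\label{Thm1}
Let
$\Phi:\R^n\times Y_1\times\dots\times Y_m\to\R^{n'}\times Y'_1\times\dots\times Y'_{m'}$
be a quasi-isometry, where all $Y_k$ and $Y'_l$ are prime.
Then $n=n'$, $m=m'$ and, after renumbering, there exist quasi-isometries
$\varphi_k:Y_k\to Y'_k$ and a number $D$ such that
$d(\pi_k\Phi(x),\varphi_k\pi_k(x))\le D$ for all $x$ and $k$.
The number $D$ and the constants of $\varphi_k$ depend only on the two spaces
and the constants of $\Phi$.
\end{Thm}

\begin{Thm}\label{Thm2}
Suppose that $\R^n\times Y_1\times\dots\times Y_m$, with each $Y_k$ prime,
is quasi-isometric to a product $M_1\times M_2$ of arbitrary metric spaces.
Then there exist a partition $\{1,\dots,m\}=I\sqcup J$ and subsets $E_i\subset M_i$ such that,
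for $Y_I=\prod_{k\in I}Y_k$ and $Y_J=\prod_{k\in J}Y_k$, the spaces
$E_1\times E_2$, $M_1\times E_2$ and $E_1\times M_2$ are quasi-isometric to
$\R^n$, $\R^n\times Y_I$ and $\R^n\times Y_J$ respectively.
In particular, if $n=0$ then $M_1$ and $M_2$ are quasi-isometric to $Y_I$ and $Y_J$.
\end{Thm}

For arbitrary metric spaces we do not know whether $E_1$ and $E_2$ are
quasi-isometric to Euclidean spaces.
For groups the Euclidean factor can be divided completely.
This is done in Section~6, and gives our main theorem.

\begin{Thm}\label{Thm3}
Let a group $G$ act cocompactly by isometries on a proper CAT(0) space $X$,
either properly or without a fixed point in $\partial X$.
Suppose that $X$ is quasi-isometric to a product $\Gamma_1\times\Gamma_2$
of finitely generated groups.
Then there exists a closed, convex, $G$-invariant, quasi-dense subspace $X'\subset X$ such that
\begin{enumerate}
\item[(1)] $X'$ splits as a product $X_1\times X_2$ of admissible spaces, and
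\item[(2)] $X_i$ is quasi-isometric to $\Gamma_i$ for $i=1,2$.
\end{enumerate}
In particular, $\partial X$ is the join $\partial X_1*\partial X_2$.
Apart from the $G$-invariance, the same holds for every admissible space $X$.
\end{Thm}

Here $\Gamma_1\times\Gamma_2$ is not assumed to act on $X$, and $G$ is not assumed to be a product.
Neither the hypothesis on $G$ nor the word ``quasi-isometric'' in (2) can be dispensed with.
Example~\ref{ex} is a cocompact CAT(0) space which is quasi-isometric to a product
of two free groups of rank two and has no quasi-dense convex subspace that splits.
Also $\Gamma_i$ need not act geometrically on any CAT(0) space:
the fundamental group of the unit tangent bundle of a closed hyperbolic surface
is quasi-isometric to $\mathbb{H}^2\times\R$ and is not a CAT(0) group.

When geodesics can be extended, the whole space splits.

\begin{Thm}\label{Thm4}
If $X$ in Theorem~\ref{Thm3} has the geodesic extension property,
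then $X=X_1\times X_2$ with $X_i$ quasi-isometric to $\Gamma_i$.
\end{Thm}

In Section~7 we obtain the quasi-isometric counterparts of the results on
products of CAT(0) groups in \cite{Ho}, and a cancellation law.
We call a finitely generated group $\Gamma$ {\it admissible} if it is quasi-isometric to
an admissible space; every CAT(0) group is admissible.
We call $\Gamma$ {\it coarsely rigid} if, in addition, all these spaces have
the same boundary $\partial\Gamma$ up to homeomorphism.

\begin{Thm}\label{Thm5}
Let $\Gamma_1$, $\Gamma_1'$ and $\Gamma_2$ be finitely generated groups.
\begin{enumerate}
\item[(1)] $\Gamma_1\times\Gamma_2$ is admissible if and only if $\Gamma_1$ and $\Gamma_2$ are.
\item[(2)] If $\Gamma_1\times\Gamma_2$ is admissible and quasi-isometric to
$\Gamma_1'\times\Gamma_2$, then $\Gamma_1$ is quasi-isometric to $\Gamma_1'$.
\item[(3)] If $\Gamma_1$ and $\Gamma_2$ are coarsely rigid, then
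$\Gamma_1\times\Gamma_2$ is coarsely rigid with boundary $\partial\Gamma_1*\partial\Gamma_2$.
\end{enumerate}
\end{Thm}

Theorem~\ref{Thm1} was proved by M.~Kapovich, B.~Kleiner and B.~Leeb \cite{KKL}
for universal covers of closed non-positively curved manifolds, and more generally
when each factor either behaves coarsely like a space of rank one or is
a symmetric space or building of higher rank.
J.~Huang \cite{Hu} has a version for a class of cube complexes, and
A.~Margolis \cite[Section~6]{Ma} has treated CAT(0) groups quasi-isometric to
products of hyperbolic spaces.
To apply \cite{KKL} to a general space one needs rank rigidity.
Very recently N.~Cavallucci, A.~Lytchak and S.~Stadler \cite{CLS1} have proved rank rigidity
for geometric actions on spaces with the geodesic extension property,
and in \cite{CLS2} they propose an extension to all geometric actions.
For spaces with a geometric action, this offers another route to
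Theorems~\ref{Thm1} and~\ref{Thm2}.
These results are stated for discrete groups, while a cocompact isometry group
need not contain a lattice, even for a tree \cite{BK}.
Our proof does not use rank rigidity or any classification of the factors,
and it covers non-discrete and non-unimodular groups.
The identification of the factors in Theorem~\ref{Thm3}, in the presence of a Euclidean factor,
is a further step even for geometric actions.

Our main tool is the visibility theorem of B.~Kleiner and U.~Lang \cite{KLa}.
A coarse product structure on $Z$ gives a quasi-isometry of $Z\times Z$ which exchanges
two copies of one factor.
We show that this quasi-isometry coarsely commutes with a finite-index subgroup of $\Isom(Z)$.
If $Z$ is prime, we then use it to construct a convex function whose minimum
would have to lie near each of two distant points.

\section{Lemmas on CAT(0) spaces and their quasi-flats}

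We refer to \cite{BH} for the basic theory.
Products carry the $\ell^2$-metric, and $B(C,r)$ is the closed $r$-neighborhood of $C$.
A subset $C\subset X$ is {\it quasi-dense} if $B(C,r)=X$ for some $r$.
Every space has a basepoint $o$.
For $\xi\in\partial X$, we write $t\mapsto\xi(t)$ for the ray from $o$ to $\xi$, and
$b_\xi$ for the Busemann function with $b_\xi(o)=0$.
If $\angle$ is the Tits angle, then
\begin{equation}\label{slope}
\lim_{t\to\infty}b_\xi(\eta(t))/t=-\cos\angle(\xi,\eta).
\end{equation}

The {\it rank} of a cocompact CAT(0) space is the largest dimension of a flat.
By \cite[Theorem~C]{K} it is finite, and it equals the asymptotic rank and
the dimension of the Tits cone.
It is a quasi-isometry invariant and is additive for products.
If the rank is $n$, a {\it top flat} is an $n$-flat, and a {\it top $(L,c)$-quasi-flat} is
the image of an $(L,c)$-quasi-isometric embedding of $\R^n$.
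A finite, possibly empty, product of prime spaces is said to be {\it reduced}.

\begin{Lemma}\label{core}
Let $G$ act cocompactly on a CAT(0) space $X$, either properly or without
a fixed point in $\partial X$.
Then $X$ has a closed, convex, $G$-invariant, quasi-dense subspace $X'=\R^n\times Y$
with $Y$ reduced.
\end{Lemma}

\begin{proof}
By cocompactness and Zorn's lemma, $G$ acts minimally on some non-empty closed convex
subspace $X'$, which is quasi-dense.
By \cite[Proposition~1.5 and Theorem~1.9]{CM1},
$X'=\R^n\times Y_1\times\dots\times Y_m$, where each $Y_k$ is irreducible and is
not a point or a line, $\Isom(Y_k)$ acts minimally,
and $\Isom(X')$ preserves the splitting up to permuting isometric factors.
Hence each $Y_k$ is cocompact.

Suppose that $\Isom(Y_k)$ fixes $\xi\in\partial Y_k$.
Every factor isometric to $Y_k$ then has a well-defined copy of $\xi$.
The barycenter of these copies in the join is a $G$-fixed point outside $\partial\R^n$.
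This contradicts the second hypothesis.
It also contradicts the first, since the fixed points of a minimal geometric action lie in
the boundary of the Euclidean factor (\cite[Corollary~2.7]{AB}, \cite[Theorem~M]{CM2}).
\end{proof}

The next lemma is contained in the proof of \cite[Theorem~A]{R}.

\begin{Lemma}\label{convex}
Let $Z$ be prime and let $G$ be a finite-index normal subgroup of $\Isom(Z)$.
If $C\subset Z$ is closed and convex and $\partial C$ is non-empty and $G$-invariant, then $C=Z$.
\end{Lemma}

\begin{proof}
By \cite[Theorem~1.10]{CM1}, $G$ acts minimally and fixes no point of $\partial Z$.
Hence the intrinsic circumradius of $\partial C$ exceeds $\pi/2$,
for otherwise $\partial C$ would have a canonical center \cite[Proposition~1.4]{BL}.
By \cite[Proposition~3.6]{CM1}, there is a minimal closed convex set $C_0$ with
$\partial C_0=\partial C$, and the union of all such sets is a closed convex set
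of the form $C_0\times C_1$.
This union is $G$-invariant, so it is $Z$.
As $Z$ is irreducible, $C_0=Z$, and the minimality of $C_0$ gives $C=Z$.
\end{proof}

\begin{Lemma}\label{flats}
A reduced space $Y$ has top flats $F_1,\dots,F_s$ with $\bigcap_j\partial F_j=\emptyset$.
Hence $\bigcap_jB(F_j,r)$ is bounded for each $r$.
\end{Lemma}

\begin{proof}
Since $\partial Y$ is compact, it suffices to show that the boundaries of all top flats
have no common point.
Products of top flats are top flats, so we may suppose that $Y$ is prime.
The closed convex set $C=\bigcap_FB(F,d(o,F))$ has the invariant boundary $\bigcap_F\partial F$.
If this is non-empty, then Lemma~\ref{convex} gives $C=Y$.
Then $\partial F=\partial Y$, and the same lemma gives $F=Y$, which is not prime.
\end{proof}

\begin{Lemma}\label{star}
Let $Z$ and $G$ be as in Lemma~\ref{convex}, and let $\Lambda\subset\partial Z$ be
non-empty and $G$-invariant.
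Then there exist $\xi_1,\dots,\xi_s\in\Lambda$ and $\lambda_1,\dots,\lambda_s>0$ such that
$\{x\in Z\,|\,\sum_j\lambda_jb_{\xi_j}(x)\le 0\}$ is bounded.
\end{Lemma}

\begin{proof}
For $\xi\in\Lambda$ and $t>0$, consider the continuous function
$\eta\mapsto 1-d(\xi(t),\eta(t))^2/2t^2$ on $\partial Z$.
It decreases to $\cos\angle(\xi,\eta)$ as $t\to\infty$.
Suppose that a convex combination of such functions is negative everywhere.
Then, by \eqref{slope}, the corresponding convex function $\sum_j\lambda_jb_{\xi_j}$
tends to infinity along every ray, and the lemma follows.

Otherwise the Hahn--Banach theorem gives a probability measure $\nu$ on $\partial Z$
for which all these functions have non-negative integral.
We show that this is impossible.
By \eqref{slope}, the convex function $f=\int b_\eta\,d\nu(\eta)$ has asymptotic slope
at most $0$ at each point of $\Lambda$.
The boundary of
$$C=\{x\in Z\,|\,f(gx)\le f(go)\text{ for all }g\in G\}$$
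consists of those $\zeta$ for which $f$ has slope at most $0$ on all of $G\zeta$.
It is $G$-invariant and contains $\Lambda$, so $\partial C=\partial Z$ by Lemma~\ref{convex}.
Thus every non-empty sublevel set of $f$ has boundary $\partial Z$, and so equals $Z$.
Hence $f$ is constant.
As each $b_\eta$ is convex and depends continuously on $\eta$,
it follows that $b_\eta$ is affine along geodesics for $\eta$ in the support of $\nu$
(cf.\ \cite{AB}).

Move distant points of the ray to such an $\eta$ into a compact set by isometries,
and pass to a limit.
We obtain a line $\sigma$ such that $b=b_{\sigma(\infty)}$ is affine.
For every $x\in Z$, the function $b$ has slope $-1$ on the ray from $x$ to $\sigma(\infty)$
and, being affine, slope $1$ on the ray from $x$ to $\sigma(-\infty)$.
So these rays form a line parallel to $\sigma$.
Hence $Z$ splits off a line \cite[Theorem~II.2.14]{BH}, a contradiction.
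\end{proof}

We write $\Lambda(Q)\subset\partial X$ for the limit set of $Q\subset X$,
and $\R_+\Lambda(Q)$ for the cone over it in the Tits cone of $X$.

\begin{Theorem}[Kleiner--Lang \cite{KLa}]\label{KL}
Let $X$ be a cocompact CAT(0) space of rank $n$ and let $Q$ be a top $(L,c)$-quasi-flat in $X$.
\begin{enumerate}
\item[(1)] $\R_+\Lambda(Q)$ is bi-Lipschitz homeomorphic to $\R^n$.
In particular, $\Lambda(Q)$ is compact for the Tits angle.
\item[(2)] For each $\epsilon>0$ there is $r_\epsilon=r_\epsilon(X,L,c)>0$ such that
if $p\in X$, $q\in Q$ and $d(p,q)\ge r_\epsilon$, then some ray from $p$ to a point of $\Lambda(Q)$
passes within $\epsilon\,d(p,q)$ of $q$.
\end{enumerate}
\end{Theorem}

For $n\ge2$, (1) is \cite[Theorem~1.9]{KLa} and (2) is \cite[Theorem~1.5]{KLa}.
The latter applies at every $p\in X$, because $Q$ is at bounded Hausdorff distance from
the support of a quasi-minimizing cycle with controlled density,
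all constants depending only on $X$, $L$ and $c$ \cite[Section~3]{KLa}.
For $n\le1$, the space $X$ is Gromov hyperbolic and both statements follow from the Morse lemma.

We fix a non-principal ultrafilter $\omega$ on $\N$.
Let $X_\omega$ be the asymptotic cone $\lim_\omega(X,d/i,o)$, with basepoint $0$.
It contains the Tits cone isometrically, $t\xi$ corresponding to the sequence $(\xi(ti))_i$.
A subset $Q\subset X$ defines $Q_\omega\subset X_\omega$, and a quasi-isometry $\Phi$
induces a bi-Lipschitz homeomorphism $\Phi_\omega$ with $\Phi_\omega(0)=0$.
We recall that the rays from any one point to $\zeta$ and $\zeta'$ are
at distance at most $t\angle(\zeta,\zeta')$ at time $t$.

\begin{Lemma}\label{cones}
Let $Q$ be a top $(L,c)$-quasi-flat in a cocompact CAT(0) space $X$.
\begin{enumerate}
\item[(1)] $Q_\omega=\R_+\Lambda(Q)$.
\item[(2)] If $C\subset X$ is closed and convex and $Q_\omega\subset C_\omega$,
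then $Q\subset B(C,r_{1/2})$.
\item[(3)] If $X=X_1\times X_2$ and $(u,v)\in Q_\omega$, then $(0,v)\in Q_\omega$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $p_i\in X$ and $q_i\in Q$ satisfy $\lim_\omega d(p_i,q_i)/i=t\in(0,\infty)$.
Apply Theorem~\ref{KL}~(2) with $\epsilon\to0$, and let $\zeta\in\Lambda(Q)$ be the
$\omega$-limit, for the Tits angle, of the endpoints of the resulting rays.
Then the rays $\rho_i$ from $p_i$ to $\zeta$ satisfy
\begin{equation}\label{ray}
\textstyle\lim_\omega d(\rho_i(ti),q_i)/i=0.
\end{equation}

(1) Taking $p_i=o$, we get $Q_\omega\subset\R_+\Lambda(Q)$.
Both sets are bi-Lipschitz copies of $\R^n$.
The first is closed in the second, and open by invariance of domain. So they are equal.

(2) If $\zeta\in\Lambda(Q)$, then $\lim_\omega d(\zeta(i),C)/i=0$ by (1),
and $\zeta\in\partial C$ by convexity.
Let $q\in Q$ and let $p$ be the point of $C$ nearest to $q$.
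All rays from $p$ to $\Lambda(Q)$ lie in $C$, so they stay at distance at least $d(p,q)$ from $q$.
Hence $d(p,q)<r_{1/2}$.

(3) We may suppose that $v\ne0$.
Represent $(u,v)$ by $q_i=(x_i,y_i)\in Q$ and take $p_i=(x_i,o)$.
Write $\zeta=(\zeta_1,\zeta_2)$ in the product of the Tits cones.
The two coordinates of \eqref{ray} give $t\zeta_1=0$ and $t\zeta_2=v$.
Thus $(0,v)=t\zeta\in Q_\omega$.
\end{proof}

\section{An ordered set preserved by quasi-isometries}

In this section we record how top quasi-flats intersect at infinity.
The construction is a variant of the one in \cite[Theorem~1.8]{KLa},
modified so that it is compatible with products.

\begin{Definition}
Let $X$ be a cocompact CAT(0) space. A {\it slice} is a set of the form
$$\{u\in X_\omega\,|\,(u,v)\in Q_\omega\},$$
where $W$ is any cocompact CAT(0) space, $Q$ is a top quasi-flat in $X\times W$ and $v\in W_\omega$.
Let $\Sigma(X)$ be the union of all slices.
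For $u,u'\in\Sigma(X)$, we write $u'\le u$ if every slice containing $u$ contains $u'$.
Identifying points which lie in the same slices, we obtain a partially ordered set $\Pi(X)$.
\end{Definition}

For example, $F_\omega$ is a slice for each top flat $F$ of $X$ (take $W$ to be a point).

\begin{Lemma}\label{functor}
Let $X$ and $X'$ be cocompact CAT(0) spaces.
\begin{enumerate}
\item[(1)] The class of $0$ is the least element of $\Pi(X)$.
If $X$ is prime, then $\Pi(X)\ne\{0\}$.
\item[(2)] For a quasi-isometry $\Phi:X\to X'$, the map $\Phi_\omega$ induces an isomorphism
$\Phi_*:\Pi(X)\to\Pi(X')$. This is compatible with composition, and quasi-isometries at
finite distance induce the same isomorphism.
\item[(3)] The equality $(X\times X')_\omega=X_\omega\times X'_\omega$ identifies
$\Pi(X\times X')$ with the ordered product $\Pi(X)\times\Pi(X')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
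(1) Every non-empty slice contains $0$ by Lemma~\ref{cones}~(3).
If $X$ is prime, its rank is positive, and a point $u\ne0$ of $(F_1)_\omega$ does not lie in
all the slices $(F_j)_\omega$ given by Lemma~\ref{flats}.

(2) The map $\Phi\times\id_W$ sends top quasi-flats to top quasi-flats.
Hence $\Phi_\omega$ sends slices to slices, and so does its inverse.

(3) A product of slices is a slice of $X\times X'$.
If we fix one coordinate in a slice of $X\times X'$, we get a slice of the other factor.
These two facts give $\Sigma(X\times X')=\Sigma(X)\times\Sigma(X')$.
By the first, $(u_1,u_1')\le(u,u')$ implies $u_1\le u$ and $u_1'\le u'$.
The converse follows from the second, by changing one coordinate at a time.
\end{proof}

If an ordered set with least element $0$ is decomposed as $\Pi=A\times B$,
we regard $A$ and $B$ as the subsets $A\times\{0\}$ and $\{0\}\times B$.
They determine the decomposition, since the coordinate $p_A(x)$ is
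the largest element of $A$ below $x$, and $x$ is the least upper bound of $p_A(x)$ and $p_B(x)$.
The following lemma is classical (cf.\ \cite{Ha}).

\begin{Lemma}\label{refine}
Two decompositions $\Pi=A\times B=A'\times B'$ have the common refinement
$$\Pi=(A\cap A')\times(A\cap B')\times(B\cap A')\times(B\cap B').$$
\end{Lemma}

\begin{proof}
If $x\in A$, then $p_{A'}(x)$ and $p_{B'}(x)$ lie below $x$, hence in $A$.
Conversely, if they lie in $A$, then $p_A(x)$ is above both, so $x=p_A(x)\in A$.
Thus $A=(A\cap A')\times(A\cap B')$, and similarly for $B$, $A'$ and $B'$.
The two resulting decompositions of $\Pi$ have the same four factors, so they agree.
\end{proof}

We now show that $\Phi_*$ determines $\Phi$ on a reduced factor, up to a uniform error.

\begin{Proposition}\label{faithful}
Let $Y$ be reduced, let $W$ be a cocompact CAT(0) space and let $\Psi$ be
an $(L,c)$-quasi-isometry of $Y\times W$.
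Suppose that $\Psi_\omega(F_\omega\times F'_\omega)\subset F_\omega\times W_\omega$
for all top flats $F\subset Y$ and $F'\subset W$.
Then $d(\pi_Y\Psi(z),\pi_Y(z))$ is bounded by a number depending only on $Y$, $W$, $L$ and $c$.
\end{Proposition}

\begin{proof}
The hypothesis is invariant under conjugation by $\Isom(Y)\times\Isom(W)$,
so we may suppose that $z$ lies in a fixed bounded set.
Fix a top flat $F'\subset W$ and flats $F_j$ as in Lemma~\ref{flats}.
By Lemma~\ref{cones}~(2), $\Psi(F_j\times F')\subset B(F_j\times W,r_{1/2})$.
Hence $\pi_Y\Psi(z)$ lies in the bounded set $\bigcap_jB(F_j,r)$,
where $r$ depends only on $Y$, $W$, $L$ and $c$.
\end{proof}

From now on, $x\approx y$ means that $d(x,y)$ is bounded by a number which depends only on
the spaces and on the quasi-isometry constants involved.
We write $\Phi^{-1}$ for a quasi-inverse of $\Phi$.

\begin{Lemma}\label{unique}
Let $Y$ be reduced and let $\Phi,\Phi':X\to Y\times W$ be quasi-isometries of
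cocompact CAT(0) spaces, with $W$ cocompact.
If $\Phi_*$ and $\Phi'_*$ have the same $\Pi(Y)$-coordinate,
then $\pi_Y\Phi(x)\approx\pi_Y\Phi'(x)$ for all $x\in X$.
\end{Lemma}

\begin{proof}
Let $\Psi=\Phi'\Phi^{-1}$.
If $(u,v)\in F_\omega\times F'_\omega$ and $\Psi_\omega(u,v)=(u',v')$,
then $u$ and $u'$ lie in the same slices, so $u'\in F_\omega$.
Thus Proposition~\ref{faithful} applies.
\end{proof}

\begin{Lemma}\label{descent}
Let $\Phi:Y\times W\to Y'\times W'$ be a quasi-isometry, where $Y$ and $Y'$ are reduced
and $W$ and $W'$ are cocompact CAT(0) spaces. Suppose that either
\begin{enumerate}
\item[(1)] $W$ and $W'$ are Euclidean spaces, or
\item[(2)] $\Phi_*\Pi(Y)=\Pi(Y')$ and $\Phi_*\Pi(W)=\Pi(W')$.
\end{enumerate}
Then $\pi_{Y'}\Phi(y,w)\approx\varphi(y)$ for a quasi-isometry $\varphi:Y\to Y'$
whose constants depend only on the spaces and the constants of $\Phi$.
\end{Lemma}

\begin{proof}
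Let $h$ be a translation of $W$ in case (1), and any isometry of $W$ in case (2).
Then Lemma~\ref{unique} applies to $\Phi$ and $\Phi\circ(\id\times h)$.
These maps $h$ act cocompactly on $W$, so $\pi_{Y'}\Phi(y,w)\approx\varphi(y):=\pi_{Y'}\Phi(y,o)$.
The map $\varphi$ is coarsely Lipschitz, and the same construction for $\Phi^{-1}$
gives a coarsely Lipschitz quasi-inverse.
\end{proof}

\section{Exchanges of a prime space}

\begin{Definition}
An {\it exchange} of a cocompact CAT(0) space $Z$ is a quasi-isometry $\tau$ of $Z\times Z$
such that, for some decomposition $\Pi(Z)=A\times B$,
$$\tau_*((a,b),(a',b'))=((a,b'),(a',b)).$$
It is {\it trivial} if $A=\{0\}$ or $B=\{0\}$.
We write $x\cdot y$ for the first coordinate of $\tau(x,y)$.
\end{Definition}

By Lemma~\ref{refine}, a composition of two exchanges is an exchange.
The purpose of this section is to show that a prime space has only trivial exchanges.

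\begin{Lemma}\label{band}
Let $\tau$ be an exchange of a prime space $Z$. Then for all $x,y,z\in Z$,
\begin{enumerate}
\item[(1)] $\tau(x,y)\approx(x\cdot y,y\cdot x)$,
\item[(2)] $(x\cdot y)\cdot z\approx x\cdot z\approx x\cdot(y\cdot z)$, and
\item[(3)] $x\cdot x\approx x$.
\end{enumerate}
Moreover, $B=\{0\}$ if $o\cdot Z$ is bounded, and $A=\{0\}$ if $Z\cdot o$ is bounded.
\end{Lemma}

\begin{proof}
Since $\tau_*$ commutes with the map induced by the flip $(x,y)\mapsto(y,x)$,
(1) follows from Lemma~\ref{unique}.
Let $\tau_{ij}$ be $\tau$ acting on the $i$-th and $j$-th coordinates of $Z^3$.
The maps induced on $\Pi(Z)^3$ by $\tau_{13}\tau_{12}$, $\tau_{13}$ and $\tau_{12}\tau_{23}$
have the same first coordinate, which gives (2).
By (1) and (2), $\tau(x\cdot x,y)\approx\tau(x,y)$.
This gives (3), since $\tau$ is a quasi-isometry.

If $o\cdot Z$ is bounded, then $x\cdot y\approx x\cdot(o\cdot y)$ is at bounded distance from
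$x\cdot(o\cdot x)\approx x$. So $\tau$ is at finite distance from the identity, and $B=\{0\}$.
In the same way, if $Z\cdot o$ is bounded, then $\tau$ is at finite distance from the flip,
and $A=\{0\}$.
\end{proof}

\begin{Lemma}\label{equiv}
Let $\tau$ be an exchange of a prime space $Z$.
Then there exists a finite-index normal subgroup $G$ of $\Isom(Z)$ such that
$g(x\cdot y)\approx gx\cdot gy$ for all $g\in G$ and $x,y\in Z$.
\end{Lemma}

\begin{proof}
The conjugates $(g\times g)\tau(g\times g)^{-1}$, $g\in\Isom(Z)$, are exchanges with
the same constants as $\tau$.
We claim that they induce only finitely many maps of $\Pi(Z)^2$.
Then we take for $G$ the kernel of the action on this finite set, and apply Lemma~\ref{unique}.

Suppose that $\tau_1,\tau_2,\dots$ are conjugates which induce pairwise distinct maps,
and let $R$ be large. The constants below do not depend on $R$.
Since $Z$ is proper and $\tau_k(o,o)\approx(o,o)$, we can find $k\ne l$ such that
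$\tau_k$ and $\tau_l$ differ by at most $1$ on a finite $1$-net of $B(o,R)\times B(o,R)$.
Then $\tau_k\approx\tau_l$ on $B(o,R)\times B(o,R)$.
By Lemma~\ref{unique}, $\tau_k\tau_k\approx\id$.
So the exchange $\tau'=\tau_k\tau_l$ satisfies $\tau'\approx\id$ on this set,
although $\tau'_*\ne\id$.

Let $x\circ y$ be the first coordinate of $\tau'(x,y)$.
By Lemma~\ref{band}, the coarsely Lipschitz map $y\mapsto o\circ y$ is unbounded and
$o\circ o\approx o$.
Moving $y$ along a geodesic, we find $z=o\circ y\in B(o,R)$ with $d(o,z)\approx R$.
Now $o\circ z\approx z$ by Lemma~\ref{band}~(2), while $o\circ z\approx o$ because $z\in B(o,R)$.
For large $R$ this is a contradiction.
\end{proof}

\begin{Theorem}\label{key}
Every exchange of a prime space $Z$ is trivial.
\end{Theorem}

\begin{proof}
Suppose that $\tau$ is a non-trivial exchange, with constants $(L,c)$.
By Lemma~\ref{band}, $Z\cdot o$ and $o\cdot Z$ are unbounded.
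Let $G$ be as in Lemma~\ref{equiv}.
In this proof, the constants in $\approx$ depend only on $Z$, $\tau$ and $G$.

We first show that $o\cdot F'$ is unbounded for some top flat $F'$.
Otherwise, for any top flats $F$ and $F'$, the point $x\cdot y\approx x\cdot(o\cdot y)$
stays at bounded distance from $x\cdot(o\cdot x)\approx x$ as $(x,y)$ ranges over $F\times F'$.
Then Proposition~\ref{faithful} applies to $\tau$ and shows that $o\cdot Z$ is bounded,
which is false.
So we can fix $F'$, points $x_i\in F'$ and elements $g_i\in G$ such that
$$g_io\approx o\cdot x_i\quad\text{and}\quad d(o,g_io)\to\infty.$$

Next we choose finitely many points of $Z\cdot o$.
For $g\in G$, the point $g(x\cdot o)\approx gx\cdot go$ is within $L\,d(o,go)+c$ of $gx\cdot o$,
up to a uniform error.
Hence the non-empty set $\Lambda=\Lambda(Z\cdot o)$ is $G$-invariant.
By Lemma~\ref{star}, there are $\xi_1,\dots,\xi_s\in\Lambda$, $\lambda_j>0$ and $r>0$
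such that $\sum_j\lambda_jb_{\xi_j}>0$ on the sphere of radius $r$ about $o$.
For $R\ge1$ let
$$U_j=\{\eta\in\partial Z\,|\,d(\eta(R),\xi_j(R))<1\}.$$
By continuity on this compact sphere and by convexity, we can fix $R$ so large that
\begin{equation}\label{min}
\sum_j\lambda_jb_{\eta_j}(x)>0\quad\text{whenever $\eta_j\in U_j$ for all $j$ and $d(o,x)\ge r$.}
\end{equation}
Put $\epsilon=1/(20R)$.
Choose $y_j\in Z\cdot o$ such that the geodesic from $o$ to $y_j$ is within $1/2$ of $\xi_j(R)$
at time $R$, and such that $d_j=d(o,y_j)$ is large; the required size is given in \eqref{large}.
If the ray from $o$ to a point $\eta$ passes within $3\epsilon d_j$ of $y_j$,
then $d(\eta(d_j),y_j)\le6\epsilon d_j$.
Since $6\epsilon R<1/2$, convexity then gives $\eta\in U_j$.

Now we show that, for each $j$, the points $g_iy_j$ lie near the projection of a single quasi-flat.
Let $u_{ij}=g_iy_j\cdot o$. Since $y_j\approx y_j\cdot o$, Lemmas~\ref{band} and~\ref{equiv} give
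$$g_iy_j\approx g_iy_j\cdot g_io\approx g_iy_j\cdot(o\cdot x_i)
\approx g_iy_j\cdot x_i\approx u_{ij}\cdot x_i.$$
The point $u_{ij}$ is within $Ld_j+c$ of $g_io\cdot o\approx(o\cdot x_i)\cdot o\approx o$.
So the sequence $(u_{ij})_i$ is bounded, and after passing to a subsequence
it has diameter at most $1$ for each $j$.
By cocompactness there are a top flat $F_j$ and $u_j\in F_j$ with $u_j\approx u_{ij}$ for all $i$.
Then $Q_j=\tau(F_j\times F')$ is a top $(L,c)$-quasi-flat in $Z\times Z$. It contains the points
$$q_{ij}=\tau(u_j,x_i)=(z_{ij},w_{ij}),\qquad\text{and}\quad d(z_{ij},g_iy_j)\le D,$$
where $D$ depends only on $Z$, $\tau$ and $G$, and not on the choice of $y_j$.
We may therefore suppose that $y_j$ was chosen with
\begin{equation}\label{large}
d_j\ge r_\epsilon(Z\times Z,L,c)+D\quad\text{and}\quad\epsilon d_j\ge2D.
\end{equation}

Let $p_{ij}=(g_io,w_{ij})$ and $\delta_{ij}=d(p_{ij},q_{ij})=d(g_io,z_{ij})$,
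so that $|\delta_{ij}-d_j|\le D$.
By Theorem~\ref{KL}~(2), the ray from $p_{ij}$ to some $\zeta_{ij}\in\Lambda(Q_j)$
passes within $\epsilon\delta_{ij}$ of $q_{ij}$, at a time at most $2\delta_{ij}$.
By Theorem~\ref{KL}~(1), after passing to a further subsequence,
there are points $\zeta_j$ with $\angle(\zeta_{ij},\zeta_j)\le\epsilon/2$ for all $i$ and $j$.
Hence the ray from $p_{ij}$ to $\zeta_j$ passes within $2\epsilon\delta_{ij}$ of $q_{ij}$.

The first coordinate of this ray is not constant, since $2\epsilon<1$.
So it runs along the ray from $g_io$ to a point $\eta_j\in\partial Z$ which is determined by $\zeta_j$,
and in particular {\it does not depend on $i$}.
That ray passes within $2\epsilon(d_j+D)+D\le3\epsilon d_j$ of $g_iy_j$.
Therefore $g_i^{-1}\eta_j\in U_j$ for all $i$ and $j$.

Let $h=\sum_j\lambda_jb_{\eta_j}$.
Since $h(g_ix)-h(g_io)=\sum_j\lambda_jb_{g_i^{-1}\eta_j}(x)$, it follows from \eqref{min} that
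$h(x)>h(g_io)$ whenever $d(x,g_io)\ge r$.
Choose $i$ and $i'$ with $d(g_io,g_{i'}o)\ge r$.
Then $h(g_{i'}o)>h(g_io)>h(g_{i'}o)$, a contradiction.
\end{proof}

\section{Some splitting theorems for quasi-isometries}

\begin{proof}[Proof of Theorem~\ref{Thm1}]
Let $Y=\prod_kY_k$ and $Y'=\prod_lY'_l$.
By Lemma~\ref{descent}~(1), $\Phi$ descends to a quasi-isometry $\varphi:Y\to Y'$.
Comparing ranks, we get $n=n'$.

Fix $k$ and $l$, and write $Y=Y_k\times W$ and $Y'=Y'_l\times W'$.
Let $\sigma$ be the isometry of $Y'\times Y'$ which interchanges the two copies of $Y'_l$.
Then $\tau=(\varphi\times\varphi)^{-1}\sigma(\varphi\times\varphi)$ is an exchange of $Y$,
with $A=\varphi_*^{-1}\Pi(W')$ and $B=\varphi_*^{-1}\Pi(Y'_l)$.
By Lemma~\ref{refine}, $\tau_*$ preserves the factors $\Pi(Y_k\times Y_k)$ and $\Pi(W\times W)$.
By Lemma~\ref{descent}~(2), $\tau$ descends to a quasi-isometry of $Y_k\times Y_k$.
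This induces the restriction of $\tau_*$, so it is an exchange of $Y_k$ for the decomposition
$$\Pi(Y_k)=(A\cap\Pi(Y_k))\times(B\cap\Pi(Y_k)).$$
By Theorem~\ref{key}, either $\Pi(Y_k)\subset A$ or $\Pi(Y_k)\subset B$.

The first alternative cannot hold for every $l$, because $\Pi(Y_k)\ne\{0\}$.
So $\varphi_*\Pi(Y_k)\subset\Pi(Y'_l)$ for some $l$.
The same applies to $\varphi^{-1}$, and distinct factors meet only in $0$.
Hence $m=m'$ and, after renumbering, $\varphi_*\Pi(Y_k)=\Pi(Y'_k)$ for all $k$.
Since $\varphi_*$ preserves least upper bounds, it also matches the complementary factors.
Now Lemma~\ref{descent}~(2) gives the maps $\varphi_k$, with constants as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm2}]
Let $X=\R^n\times Y_1\times\dots\times Y_m$ and let $f:M_1\times M_2\to X$ be a quasi-isometry.
The isometry $((x,y),(x',y'))\mapsto((x,y'),(x',y))$ of $(M_1\times M_2)^2$
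is conjugated by $f\times f$ to a quasi-isometry of $X\times X$.
By Theorem~\ref{Thm1}, for each $k$, the point $\pi_kf(x,y')$ is at bounded distance
from a function of $f(x,y)$ alone or from a function of $f(x',y')$ alone.
Let $I$ be the set of $k$ for which the first case holds, and let $J$ be its complement.
Then there are coarsely Lipschitz maps $\alpha:M_1\to Y_I$ and $\beta:M_2\to Y_J$ such that
\begin{equation}\label{ab}
\pi_{Y_I}f(x,y)\approx\alpha(x)\quad\text{and}\quad\pi_{Y_J}f(x,y)\approx\beta(y).
\end{equation}
Let $E_1=\alpha^{-1}(B(o,R))$ and $E_2=\beta^{-1}(B(o,R))$.
The image of $f$ is quasi-dense. So for large $R$, the images of
$E_1\times E_2$, $M_1\times E_2$ and $E_1\times M_2$ are at finite Hausdorff distance from
$\R^n\times\{o\}\times\{o\}$, $\R^n\times Y_I\times\{o\}$ and $\R^n\times\{o\}\times Y_J$
respectively.
If $n=0$, then $E_1$ and $E_2$ are bounded.
\end{proof}

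\section{A splitting theorem for CAT(0) spaces quasi-isometric to a product group}

It remains to divide the Euclidean factor. We use three known results.

\begin{Theorem}\label{tools}
The following statements hold.
\begin{enumerate}
\item[(1)] {\rm(Breuillard--Green--Tao \cite[Corollary~1.7]{BGT})}
For each $K$ there is $K'$ such that every finite non-empty symmetric subset $U$ of a group with
$|U^2|\le K|U|$ is covered by $K'$ left cosets of a finite-by-nilpotent subgroup.
\item[(2)] {\rm(Guichardet \cite{Gu})}
If an orthogonal representation of a finitely generated nilpotent group on a Hilbert space has
no non-zero invariant vector, then each of its $1$-cocycles is a pointwise limit of coboundaries.
\item[(3)] {\rm(Schreiber; see \cite[Theorem~2.2]{F})}
If $S\subset\R^d$ is non-empty, discrete and symmetric, and $S+S\subset S+T$ for a finite set $T$,
then $S$ is at finite Hausdorff distance from a linear subspace.
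\end{enumerate}
\end{Theorem}

\begin{Proposition}\label{group}
In the proof of Theorem~\ref{Thm2}, suppose that $M_1$ is a finitely generated group $\Gamma$
with a word metric $d(x,y)=|x^{-1}y|$.
Then $\Gamma$ is quasi-isometric to $\R^k\times Y_I$ for some $k\ge0$.
\end{Proposition}

The proof has four steps.
The first is a form of the polynomial growth theorem for approximate groups
of E.~Hrushovski and S.~Machado (see \cite{Hr} and \cite{CHT}).
The second adapts an averaging argument from \cite{CTV}.
In the last we trivialize a bundle by means of a Lipschitz section,
as is done for group extensions in \cite{KLe}.

\begin{proof}
Let $e(\gamma)$ be the $\R^n$-coordinate of $f(\gamma,o)$, and let
$\kappa(v,y)$ be the $\Gamma$-coordinate of $f^{-1}(v,y,\beta(o))$.
By \eqref{ab}, the map $(e,\alpha):\Gamma\to\R^n\times Y_I$ is a quasi-isometric embedding,
and the coarsely Lipschitz map $\kappa:\R^n\times Y_I\to\Gamma$ satisfies
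\begin{equation}\label{kappa}
\kappa(e(\gamma),\alpha(\gamma))\approx\gamma\quad\text{and}\quad\alpha\kappa(v,y)\approx y.
\end{equation}
The left translations of $\Gamma$ are conjugated by $f$ to quasi-isometries of $X$
with uniform constants.
By Lemma~\ref{descent}~(1) and \eqref{ab}, there is $c_0$ such that
\begin{equation}\label{left}
d(\alpha(\gamma x),\alpha(\gamma y))\le c_0\,d(\alpha(x),\alpha(y))+c_0
\qquad(\gamma,x,y\in\Gamma).
\end{equation}

We call $V\subset\Gamma$ {\it vertical} if $\alpha(V)$ is bounded.
Finite sets are vertical and, by \eqref{left}, so are products and inverses of vertical sets.
By \eqref{kappa}, $V_0=\kappa(\R^n\times\{o\})$ is vertical, and
every vertical set lies in a bounded neighborhood of $V_0$.
We call $V$ {\it full} if it is at finite Hausdorff distance from $V_0$.
Thus if $V$ is full and $V'$ is vertical, then $V'\subset VT$ for a finite set $T$.
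For each full set $V$ there is $c>0$ with the following properties.
\begin{enumerate}
\item[(a)] Any $x,y\in V$ are joined by a chain in $V$ of at most $c\,d(x,y)$ steps,
each of length at most $c$.
\item[(b)] $\|e(x\gamma)-e(x)\|\ge|\gamma|/c-c$ for all $x\in\Gamma$ and $\gamma\in V$.
\end{enumerate}
For (a), apply $\kappa(\cdot,o)$ to the segment from $e(x)$ to $e(y)$.
For (b), note that $d(\alpha(x\gamma),\alpha(x))$ is bounded by \eqref{left}.

Let $U=V_0\cup V_0^{-1}\cup\{1\}$. For a subgroup $H$, the following are equivalent:
$U$ meets only finitely many left cosets of $H$; $U^2\cap H$ is full; $H$ contains a full set;
every vertical set meets only finitely many left cosets of $H$.
Indeed, the first condition and the symmetry of $U$ give $U\subset(U^2\cap H)T$
with $T\subset U$ finite, and the third gives $V^{-1}\subset HT'$ with $T'$ finite
for each vertical $V$.
We call such a subgroup {\it large}.
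By the last condition, conjugates, finite intersections and finite-index subgroups of
large subgroups are large.

\smallskip
{\it Step 1: There is a large, finitely generated, nilpotent subgroup $N$.}

Let $U_r=U\cap B(1,r)$ for large $r\in\N$, and choose a finite set $T$ with $U^4\subset UT$.
The map $e$ embeds $U^2$ quasi-isometrically in $\R^n$.
So $U_r^2$ is a union of at most $K_0$ sets of diameter at most $r/2$, with $K_0$ independent of $r$.
Each of these has a left translate in $U^4\cap B(1,r/2)\subset U_rT$.
Hence $|U_r^2|\le K_0|T||U_r|$.
By Theorem~\ref{tools}~(1), $U_r$ is covered by $K'$ left cosets of
a finite-by-nilpotent subgroup $H_r$, with $K'$ independent of $r$.

Let $H$ be the subgroup of elements which lie in $H_r$ for $\omega$-almost all $r$.
Among any $K'+1$ elements of $U$, two lie in the same left coset of $H$. So $H$ is large.
By (a), the full set $U^2\cap H$ generates a finitely generated subgroup of $H$.
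This large subgroup lies in some $H_r$, so it has a nilpotent subgroup $N$ of finite index.

\smallskip
{\it Step 2: There is a homomorphism $\chi:N\to\R^k$ which restricts to
a quasi-isometry from each full subset of $N$ to $\R^k$.}

For $\gamma,\delta\in N$, average the bounded function
$x\mapsto\|e(x\gamma)-e(x\delta)\|^2$ by a right-invariant mean on $N$.
The result is a left-invariant kernel of conditionally negative type.
So it equals $\|b(\gamma)-b(\delta)\|^2$ for a $1$-cocycle $b$ of
an orthogonal representation of $N$.
Write $b=\chi_0+b'$, where $\chi_0$ is the component in the space of invariant vectors.
Then $\chi_0$ is a homomorphism, whose image spans a finite-dimensional space.
By Theorem~\ref{tools}~(2), $b'$ is arbitrarily close to a coboundary on a finite generating set.
Hence $\|b'(\gamma)\|$ is sublinear in the word length $|\gamma|_N$.

Every vertical subset $V$ of $N$ lies in a full subset of $N$ which contains $1$.
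For $\gamma\in V$, the lengths $|\gamma|_N$ and $|\gamma|$ are therefore comparable by (a),
and $\|b(\gamma)\|\ge|\gamma|/c-c$ by (b).
So $\|\chi_0(\gamma)\|$ is comparable to $|\gamma|$ on $V$, up to an additive constant.
Applying this to $V^{-1}V$, we see that $\chi_0$ is a quasi-isometric embedding
on every vertical subset of $N$.

For $V=U^2\cap N$ we have $V^2\subset VT$ with $T\subset N$ finite.
By Theorem~\ref{tools}~(3), $\chi_0(V)$ is at finite Hausdorff distance from a subspace $\R^k$.
Let $\chi$ be $\chi_0$ followed by the orthogonal projection to this subspace.

\smallskip
We fix a quasi-inverse $\theta:\R^k\to U^2\cap N$ of $\chi$.

{\it Step 3: There is a homomorphism $\Delta:\Gamma\to GL_k(\R)$ with
$\sup_\gamma\|\Delta(\gamma)\|<\infty$ such that}
\begin{equation}\label{Delta}
\sup_{v\in\R^k}d(\gamma\theta(v),\theta(\Delta(\gamma)v))<\infty
\quad\text{\it for each }\gamma\in\Gamma.
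\end{equation}

Fix $\gamma$. The subgroup $N'=N\cap\gamma^{-1}N\gamma$ is large,
so $\theta$ is at finite distance from a map $\theta':\R^k\to N'$.
The elements $\theta'(v+w)^{-1}\theta'(v)\theta'(w)$ form a vertical subset of $N'$
on which $\chi$ is bounded. By Step~2 this set is finite.
Hence the map $\psi(v)=\chi(\gamma\theta'(v)\gamma^{-1})$ is additive up to a bounded error.
It is also bounded on bounded sets.
So it is at finite distance from the linear map $\Delta(\gamma)v=\lim_j2^{-j}\psi(2^jv)$.

The set $\gamma\theta'(\R^k)\gamma^{-1}\subset N$ is vertical.
By Step~2, $\gamma\theta'(v)\gamma^{-1}$ stays at bounded distance from $\theta(\psi(v))$.
It also stays at bounded distance from $\gamma\theta(v)$, which proves \eqref{Delta}.
Since $\theta$ is a quasi-isometric embedding, \eqref{Delta} determines the linear map
$\Delta(\gamma)$ uniquely, and so $\Delta$ is a homomorphism.
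Left translations are isometries, so \eqref{Delta} also gives $\|\Delta(\gamma)\|\le L^2$,
where $L$ is the multiplicative constant of $\theta$.

\smallskip
{\it Step 4: The quasi-isometry.}

Let $\theta_\gamma(v)=\gamma\theta(\Delta(\gamma)^{-1}v)$.
By Step~3, these are quasi-isometric embeddings of $\R^k$ with uniform constants.
For a generator $s$ and $w=\Delta(\gamma s)^{-1}v$, we have
$$d(\theta_{\gamma s}(v),\theta_\gamma(v))=d(s\theta(w),\theta(\Delta(s)w)).$$
By \eqref{Delta} there is $c_1$ with
$d(\theta_\gamma(v),\theta_\delta(v))\le c_1d(\gamma,\delta)$ for all $\gamma$, $\delta$ and $v$.
Let $\sigma(y)=\kappa(0,y)$ and define
$$\Theta:\R^k\times Y_I\to\Gamma,\qquad\Theta(v,y)=\theta_{\sigma(y)}(v).$$
Then $\Theta$ is coarsely Lipschitz.
As $\theta(\R^k)$ is vertical, \eqref{kappa} and \eqref{left} show that $\alpha\Theta(v,y)$ is
at bounded distance from $y$.
So $d(y,y')$ is bounded by a fixed affine function of $d(\Theta(v,y),\Theta(v',y'))$.
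The same then holds for $d(\Theta(v,y),\Theta(v',y))$, and hence for $\|v-v'\|$.
Thus $\Theta$ is a quasi-isometric embedding.

Finally, by \eqref{kappa} and \eqref{left}, the elements $\sigma(\alpha(\gamma))^{-1}\gamma$,
$\gamma\in\Gamma$, form a vertical set.
It lies in a bounded neighborhood of the full set $\theta(\R^k)$.
Hence the image of $\Theta$ is quasi-dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm3}]
Let $X'=\R^n\times Y_1\times\dots\times Y_m$ be given by Lemma~\ref{core},
or by the definition of an admissible space.
It is quasi-isometric to $\Gamma_1\times\Gamma_2$.
By Proposition~\ref{group}, applied to each factor,
$\Gamma_1$ and $\Gamma_2$ are quasi-isometric to $X_1=\R^{k_1}\times Y_I$ and
$X_2=\R^{k_2}\times Y_J$ respectively.
The spaces $X'$ and $X_1\times X_2$ are quasi-isometric, so they have the same rank.
Hence $k_1+k_2=n$, and $X'$ is isometric to $X_1\times X_2$.
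Therefore $\partial X=\partial X'=\partial X_1*\partial X_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm4}]
If $x\notin X'$, extend the geodesic from the nearest point of $X'$ through $x$.
The distance to $X'$ is convex and increasing along this ray, hence unbounded.
Since $X'$ is quasi-dense, we conclude that $X'=X$.
\end{proof}

The following example shows that Theorems~\ref{Thm3} and~\ref{Thm4} fail
if the action of $G$ is only assumed to be cocompact.

\begin{Example}\label{ex}
Let $T$ be the $3$-regular tree, with its edges oriented towards a fixed end.
Let $X$ be the square complex $T\times T$, where each square is metrized as a rhombus with unit sides.
The angle is $2\pi/3$ at the corners where both sides are outgoing or both are incoming,
and $\pi/3$ at the other two corners.

The link of a vertex is the complete bipartite graph on $\{u,d_1,d_2\}$ and $\{u',d_1',d_2'\}$,
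where $u$ and $u'$ are the outgoing edges.
The edges $ud_j'$ and $d_iu'$ have length $\pi/3$, and the others have length $2\pi/3$.
The cycle $d_1d_1'd_2d_2'$ has length $8\pi/3$, every other $4$-cycle has length $2\pi$,
and every $6$-cycle has length at least $2\pi$.
By \cite[Chapter~II.5]{BH}, $X$ is a proper CAT(0) space, and it has the geodesic extension property
because it has no free faces.
The product of two copies of the stabilizer of the end acts cocompactly on $X$ by isometries.
Also $X$ is bi-Lipschitz homeomorphic to the usual product $T\times T$,
so it is quasi-isometric to a product of two free groups of rank two.

As in the last proof, the only closed convex quasi-dense subspace of $X$ is $X$.
If $X$ were a non-trivial product, the link would be a one-dimensional spherical join,
that is, a complete bipartite graph with edges of length $\pi/2$.
The length of every embedded circle would then be a multiple of $\pi$.
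Since there is one of length $8\pi/3$, the space $X$ does not split.
\end{Example}

\section{On products of groups quasi-isometric to CAT(0) spaces}

\begin{proof}[Proof of Theorem~\ref{Thm5}]
(1) A product of admissible spaces is admissible. The converse is part of Theorem~\ref{Thm3}.

(2) All three groups are admissible by (1).
To an admissible group, assign the dimension of the Euclidean factor and the list,
with multiplicities, of the quasi-isometry classes of the prime factors of
an admissible space quasi-isometric to it.
By Theorem~\ref{Thm1} this is well defined, and it is a complete quasi-isometry invariant.
It is additive for products, so the contribution of $\Gamma_2$ can be cancelled.

(3) Let $X$ be an admissible space quasi-isometric to $\Gamma_1\times\Gamma_2$.
By Theorem~\ref{Thm3}, $\partial X=\partial X_1*\partial X_2$,
where $X_i$ is admissible and quasi-isometric to $\Gamma_i$.
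Since $\Gamma_i$ is coarsely rigid, $\partial X$ is homeomorphic to
$\partial\Gamma_1*\partial\Gamma_2$.
\end{proof}

\end{document}
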